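# Spectral rigidity and complete delocalization of the Anderson model on random regular graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Anderson model on random regular graphs with $N$ sites, at any fixed connectivity and any disorder strength. Our results hold at every energy in the delocalized phase of the infinite Bethe lattice. We prove that the number of levels in a window of width $\omega$ agrees with the cavity prediction up to $N^{\epsilon}(1+\sqrt N\,\omega)$. We also prove that its variance is at least $cN\omega^2$ for $N^{-1/2+\epsilon}\le\omega\le c$. Random-matrix rigidity therefore holds, up to factors $N^\epsilon$, until $\omega\approx N^{-1/2}$, and fails beyond this scale, far below the Thouless energy. Finally, every eigenvector has intensities at most $(\log N)^C/N$, so that all fractal dimensions $D_q$ with $q>0$ equal one.

## I. Introduction

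The Anderson model on the infinite Bethe lattice is solved by a recursion for its Green's functions [1]. What this solution implies for a finite random regular graph (RRG) has long been debated. Some works proposed a delocalized but multifractal phase [2], while others found ergodicity up to the transition [3].

Biroli and Tarzia [4] solved the recursion numerically on very large samples. They concluded that ergodicity is restored above a crossover size, and that the level statistics is then of Wigner–Dyson type within an $N$-independent Thouless energy. They also pointed out the lack of a rigorous finite-size error estimate for the cavity method.

Here we prove a quantitative form of ergodicity in the entire delocalized phase, with a sharp error for the cavity prediction of the level count. The result confirms the conclusion of [4] for wave-functions and corrects it for the number variance: the window of random-matrix rigidity shrinks as $N^{-1/2}$. This scale was predicted by Tikhonov and Mirlin [5].

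Section II gives the model, earlier results and the theorem. Section III establishes the stability of the cavity equations on the infinite lattice, and Sec. IV carries it over to finite graphs. Section V derives the statements on levels and wave-functions, and Sec. VI concludes. Four technical proofs are in the appendices.

## II. Model and state of the art

Let $H=\mathcal A+V$, where $\mathcal A$ is the adjacency matrix of a uniform simple graph with $N$ sites and fixed degree $d=k+1\ge3$. The potentials $V_x$ are i.i.d. with a bounded, compactly supported density. This covers the box distribution of any width $W$. We write
$$z=E+i\eta,\qquad G=(H-z)^{-1},\qquad m_N=N^{-1}\operatorname{Tr}G,\qquad M=N\eta .$$
A dot denotes $\partial_z$, and $\mathbb H$ is the open upper half-plane.

On the Bethe lattice the cavity Green's function obeys
$$\Gamma=\Big(V-z-\sum_{j=1}^k\Gamma_j\Big)^{-1}.\tag{1}$$
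Its law $\mu_z$ is a fixed point of $T_z$, where $T_z\nu$ is the law of the right side for i.i.d. inputs of law $\nu$. For $d$ such inputs set
$$m_z[\nu]=\mathbb E\Big(V-z-\sum_{j=1}^dg_j\Big)^{-1},\qquad m(z)=m_z[\mu_z].$$
Then $m$ is the Stieltjes transform of the density of states $\rho$, which is bounded. The **delocalized phase** is
$$\mathcal D=\{E:\ \operatorname{Im}\Gamma(E+i\eta)\text{ does not tend to }0\text{ in probability as }\eta\downarrow0\}.$$
Up to a null set, it is the essential support of the absolutely continuous spectrum. Large parts of it have been located rigorously [6–9].

On the RRG without disorder, local laws, optimal rigidity and bulk universality are known [10,11]. At weak disorder, quantum ergodicity was proved in [12], and a recent preprint proves GOE local statistics [13]. For Gaussian disorder and large degree, Liu and Lopatto [14] established a mobility edge. Their delocalization criterion averages eigenvectors over $N$-independent windows.

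Non-rigorous calculations give a level compressibility that vanishes with $\omega$ [15], and a crossover of the number variance from $\log(N\omega)$ to $N\omega^2$ [5]. To our knowledge, this crossover scale has not been proved at any fixed nonzero disorder.

For deterministic $Y$, write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X\|_{L^p}\le N^\epsilon Y$ for all fixed $p,\epsilon>0$ and large $N$, uniformly in the parameters. For polynomially bounded $X$ and $1/Y$, this is equivalent to $|X|\le N^\epsilon Y$ holding with *overwhelming* probability, that is, $1-O(N^{-D})$ for all $D$. Let $\mathcal N(J)$ be the number of eigenvalues in $J$.

**Theorem.** *The set $\mathcal D$ is open. For each compact interval $I\subset\mathcal D$ there are $c,C>0$ such that the following hold for every $\epsilon>0$ and large $N$.*

*(i) For $E\in I$, $N^{\epsilon-1}\le\eta\le1$ and every interval $J\subset I$,*
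$$m_N(z)-m(z)\prec\frac1{N\eta}+\frac1{\sqrt N},\qquad \mathcal N(J)-N\int_J\rho\ \prec\ 1+\sqrt N\,|J|.$$
*In particular, $\operatorname{Var}\mathcal N(J)\le N^\epsilon(1+N|J|^2)$.*

*(ii) If $J\subset I$ and $N^{-1/2+\epsilon}\le|J|\le c$, then $\operatorname{Var}\mathcal N(J)\ge cN|J|^2$.*

*(iii) With probability $1-o(1)$, every normalized eigenvector with eigenvalue in $I$ satisfies $\max_x|\psi(x)|^2\le(\log N)^C/N$.*

The proof borrows several ideas:

- convexity in the hyperbolic plane [16] and current conservation [7,12,17];
- bivariate recursions [18] and holomorphic test functions [9];
- site addition and stationarity of the Bethe free energy [19];
- exchangeable-pair concentration [20], continuity in $\eta$ [21], and boundary switchings [10].

## III. Stability of the cavity equations on the Bethe lattice

### A. Current conservation

Take bounded $V,z$ with $\eta\ge0$, and incoming messages $g_1,\dots,g_d\in\mathbb H$. Put $y_j=\operatorname{Im}g_j$, $Y_a=\sum_{j\ne a}y_j$, and
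$$\mathcal G=\Big(V-z-\sum_jg_j\Big)^{-1},\qquad h_a=\Big(V-z-\sum_{j\ne a}g_j\Big)^{-1}.$$
Then $\mathcal G=h_a/(1-g_ah_a)$ and $\operatorname{Im}h_a=|h_a|^2(\eta+Y_a)$. The symmetric transmission weight
$$t(g,h)=\frac{\operatorname{Im}g\,\operatorname{Im}h}{|1-gh|^2}\le\frac14$$
therefore satisfies $t_a:=t(g_a,h_a)=|\mathcal G|^2y_a(\eta+Y_a)$.

Variations $\delta g_j=y_ju_j$ produce $\delta h_a=v_a\operatorname{Im}h_a$, where
$$v_a=\frac{h_a}{\bar h_a}\sum_{j\ne a}\frac{y_j}{\eta+Y_a}\,u_j.\tag{2}$$
Write $[g]=(1+|g|^2)/\operatorname{Im}g\ge2$ and $\operatorname{osc}u=\max_{j,l}|u_j-u_l|$.

**Lemma 1.** *If $p\ge2$ and all $[g_j]\le R$, then, with $C=C(p)$,*
$$(\operatorname{osc}u)^p\le R^C\sum_at_a\big(|u_a|^p-|v_a|^p\big),\tag{3}$$
$$|u_a|\le R^C\big(|v_a-u_a|+\operatorname{osc}u\big).\tag{4}$$

*Proof.* The weights in (2) are at least $R^{-C}$ and sum to at most one. Uniform convexity gives
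$$|v_a|^p\le\sum_{j\ne a}\frac{y_j|u_j|^p}{\eta+Y_a}-R^{-C}\max_{j,l\ne a}|u_j-u_l|^p .$$
Multiply by $t_a\ge R^{-C}$ and sum over $a$. The coefficient of $|u_j|^p$ is $|\mathcal G|^2y_jY_j\le t_j$. Every pair $j,l$ occurs because $d\ge3$. This proves (3).

Next, $|v_a-\lambda_au_a|\le\operatorname{osc}u$ with $\lambda_a=(h_a/\bar h_a)Y_a/(\eta+Y_a)$. Since $|1-\lambda_a|\ge\operatorname{Im}h_a/|h_a|$, (4) follows. ∎

### B. The delocalized solution

The next two statements are proved in Appendices A and B.

**Proposition 2.** *For $\eta\ge0$, $T_z$ has at most one fixed point carried by $\mathbb H$. Any other fixed point on $\overline{\mathbb H}$ requires $\eta=0$ and is carried by $\mathbb R$. The set $\mathcal D$ is open, and $\mu_z$ extends continuously to $\mathbb H\cup\mathcal D$ as a law on $\mathbb H$.*

**Proposition 3.** *On $I+i(0,3]$, the variable $[\Gamma]$ and all $z$-derivatives of $\Gamma$ are bounded in every $L^p$, $p<\infty$. Hence $\Gamma$ and its derivatives extend continuously in $L^p$ to $I$.*

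### C. Linear response

Let $H^\infty$ be the space of bounded holomorphic functions on $\mathbb H$. For a measure $\nu$ on $\mathbb H$, set
$$\|\nu\|_*=\sup\{|\nu(f)|:f\in H^\infty,\ \|f\|_\infty\le1\}.$$

**Proposition 4.** *Let $\nu$ be a law on $\mathbb H$ and $z\in I+i(0,3]$. If $\|\nu-\mu_z\|_*\le c$, then*
$$\|\nu-\mu_z\|_*\le C\|\nu-T_z\nu\|_*.\tag{5}$$
*Moreover, there is $w_z\in H^\infty$, uniformly bounded and Lipschitz in $z$, such that*
$$m_z[\nu]-m(z)=d\,(\nu-T_z\nu)(w_z)+O\big(\log(2+1/\eta)\,\|\nu-\mu_z\|_*^2\big).\tag{6}$$

*Proof.* Let $\Sigma$ be a sum of $k-1$ independent copies of $\Gamma$. Define
$$L_zf(g)=k\,\mathbb Ef(h(g)),\qquad h(g)=(V-z-\Sigma-g)^{-1}.$$
By the Schwarz–Pick lemma, $|\partial_zf(h(g))|\le\|f\|_\infty|1+\dot\Sigma|/\operatorname{Im}\Sigma$. Proposition 3 thus makes $L_z$ Lipschitz in operator norm up to $\eta=0$.

If the cavity variables are confined to a compact subset of $\mathbb H$, a composition of two maps $h$ sends $\mathbb H$ into a fixed compact subset. By Montel's theorem, $L_z^2$ is a norm limit of compact operators. Hence $1-L_z$ is Fredholm of index zero on $H^\infty/\mathbb C$.

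To prove injectivity, start from $u^{(0)}=\phi(\Gamma)$ with $|\phi|\le1$, and iterate (2) on the tree to obtain $u^{(\ell)}$, with $|u^{(\ell)}|\le1$. Let $\Gamma'$ be an independent copy of $\Gamma$. By (3), $\mathbb E\,t(\Gamma,\Gamma')|u^{(\ell)}|^2$ decreases, and $\operatorname{osc}u^{(\ell)}\to0$ in probability.

With $c_\ell=\mathbb Eu^{(\ell)}$, it follows that $u^{(\ell)}-c_\ell\to0$ and $c_{\ell+1}-\lambda_ac_\ell\to0$ in $L^2$. The variable $\lambda_a$ is not constant, since $V$ has a density. Therefore $u^{(\ell)}\to0$.

Suppose now that $L_zf-f$ is constant. Then $f'(g)=k\,\mathbb E[h(g)^2f'(h(g))]$, so $\mathbb E[f'(\Gamma)\operatorname{Im}\Gamma\,u^{(\ell)}]$ does not depend on $\ell$. It must vanish for every $\phi$. Thus $f'=0$ almost everywhere for the atomless law $\mu_z$, and $f$ is constant.

It follows that $(1-L_z)^{-1}$ is bounded and Lipschitz on $I+i[0,3]$. Expanding $\nu^{\otimes k}$ around $\mu_z^{\otimes k}$ and integrating one variable at a time gives
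$$(\nu-T_z\nu)(f)=(\nu-\mu_z)\big((1-L_z)f\big)+O\big(\|f\|_\infty\|\nu-\mu_z\|_*^2\big).$$
This proves (5).

The linear term of $m_z[\nu]-m$ is $d\,(\nu-\mu_z)(f_z)$, where $f_z(g)=\mathbb E(V-z-g-\sum_{j\le k}\Gamma_j)^{-1}$ is bounded and Lipschitz in $z$. The remainder is as stated in (6), because the $V$-average of $\mathcal G$ is $O(\log(2+1/\eta))$. Take $w_z=(1-L_z)^{-1}f_z$, normalized by $w_z(i)=0$. ∎

## IV. The cavity equations on a finite graph

We work with uniform pairings of $dN$ half-edges without self-loops. Such a graph is simple with probability bounded below [22], so all $\prec$ estimates transfer to the RRG.

### A. Messages and the addition of a site

Cutting an edge creates two *ports*. Attaching a *lead* to a port at $x$ means adding $-i$ to $H_{xx}$.

For a set of cut edges, let $P$ have one column $\delta_x$ for each port. Let $\sigma$ exchange the two ports of each edge, and put $K=\sigma+i$. Define
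$$Q=P^T(H-P\sigma P^T-z)^{-1}P,\qquad \Phi=2\sqrt\eta\,(H-PKP^T-z)^{-1}P,$$
$$B=\frac{P^T\Phi}{2\sqrt\eta},\qquad S=1+2iB=\frac{1+iQ}{1-iQ}.$$
The Ward identity gives $\Phi^*\Phi\le1-S^*S$, with equality if $H$ carries no other leads. Hence $\|S\|,\|B\|\le1$, and $\|\eta\dot S\|\le1$ by Cauchy's estimate.

The matrix $U=1+BK=(1-P^TGPK)^{-1}$ has norm at most 3. For two Hamiltonians sharing the cut edges, the resolvent identity gives
$$\Phi=2\sqrt\eta\,GPU^T,\qquad B-B'=UP^T(G-G')PU'^T.\tag{7}$$

For a single oriented edge $e=(x\to y)$, let $s_e$ be the $xx$ entry of $S_e$ and $\tau_e$ its off-diagonal entry. The **message** is
$$g_e=i\,\frac{1-s_e}{1+s_e}\in\mathbb H,\qquad\text{so that}\quad [g_e]\asymp(1-|s_e|)^{-1}.$$
Let $\nu=\nu_z$ be the empirical law of the messages.

Now sample $d$ distinct edges $e_1,\dots,e_d$ with random orientations, and cut them. Join their tails to a new site $o$ with a fresh potential, and attach leads to their heads. A superscript $+$ refers to the resulting system, and $\mathbb E_0$ is the expectation given the original one.

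Call a site of the new system *admissible* if it has no lead and, for each $j$, its $j$th neighbor does not carry the $j$th lead. All but $O(1)$ sites are admissible. For a site observable $F$, let $\bar F^+$ be its average over these sites.

**Lemma 5.**

*(a) If $\Psi^+$ is invariant and $F$ covariant under relabeling of sites, then $\mathbb E[F(o)\Psi^+]=\mathbb E[\bar F^+\Psi^+]$.*

*(b) Summing over the sites and edges common to both systems,*
$$\sum_x|G_{xx}-G^+_{xx}|+\sum_e\big(\|S_e-S^+_e\|+\eta\|\dot S_e-\dot S_e^+\|\big)\le C/\eta .$$

*(c) Let $S$ belong to all $d$ sampled edges. Put $S^0=\oplus_jS_{e_j}$ and $U_0=\oplus_jU_{e_j}$, and let $G_1$ be the off-block-diagonal part of $P^TGP$. There is $\xi\ge0$ with $\mathbb E_0\xi^2\le C/M$ such that*
$$\|S-S^0\|+\eta\|\dot S-\dot S^0\|\le C\xi,\qquad S-S^0=2iU_0G_1U_0^T+O(\xi^2).$$

*Proof.* (a) The construction is a bijection onto the systems in which $o$ is admissible. After a random relabeling, $o$ is therefore uniform among the admissible sites.

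(b) The difference $G-G^+$ has bounded rank and norm at most $2/\eta$. Apply (7) to each rank-one term and use Cauchy–Schwarz. Cauchy's formula gives the derivative bound.

(c) The algebra behind (7) gives $B-B^0=UG_1U_0^T$ and $U-U_0=(B-B^0)K$. The $(j,l)$ block of $G_1U_0^T$ is $P_{e_j}^T\Phi_{e_l}/(2\sqrt\eta)$. Since $\|\Phi_{e_l}\|\le1$, its mean square over $e_j$ is $O(1/M)$. Take $\xi=\|G_1U_0^T\|+\eta\|\dot S-\dot S^0\|$, and bound the second term by Cauchy's formula on a circle of radius $\eta/2$. ∎

Write the tail block of $S$ as $(1+i\tilde Q)(1-i\tilde Q)^{-1}$. Schur's formula gives $G^+_{oo}$ and the $Q$-matrix of the $a$th edge at $o$:
$$G^+_{oo}=\Big(V_o-z-\sum_{j,l}\tilde Q_{jl}\Big)^{-1},\qquad \begin{pmatrix}h&-hq\\-hq&\tilde Q_{aa}+hq^2\end{pmatrix}.\tag{8}$$
Here $h=(V_o-z-\sum_{j,l\ne a}\tilde Q_{jl})^{-1}$ and $q=\sum_{j\ne a}\tilde Q_{ja}$. When $S=S^0$ we have $\tilde Q=\operatorname{diag}(g_{e_j})$, and (8) reduces to the tree formulas.

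**Lemma 6.** *Let $Z$ be invariant under relabeling, with $|Z^+-Z|\le\kappa$. Put $\Delta=\bar F^+-F(o)$. For integers $p\ge1$ and an absolute constant $C$,*
$$\|Z\|_{2p}\le C\Big(\|Z-\mathbb E_0\Delta\|_{2p}+\sqrt{p\,\big\|\mathbb E_0|\Delta||Z^+-Z|\big\|_p}+p\kappa\Big).$$

*Proof.* Put $\Psi(Z)=|Z|^{2p-2}\bar Z$. By Lemma 5(a),
$$\mathbb E|Z|^{2p}=\mathbb E\big[(Z-\mathbb E_0\Delta)\Psi(Z)\big]+\mathbb E\big[\Delta(\Psi(Z)-\Psi(Z^+))\big].$$
Use $|\Psi(Z)-\Psi(Z^+)|\le2p(|Z|+\kappa)^{2p-2}|Z^+-Z|$ and Hölder's inequality. We may assume $\|Z\|_{2p}\ge p\kappa$, and then $(\|Z\|_{2p}+\kappa)^{2p-2}\le e^2\|Z\|_{2p}^{2p-2}$. ∎

### B. A priori bounds

Let $\operatorname{dist}(\nu,\nu')=\sum_n2^{-n}|\nu(f_n)-\nu'(f_n)|$, where the $f_n$ are dense among the 1-Lipschitz functions of $s$ bounded by one. Appendices C and D prove the following two statements.

**Proposition 7.** *For each $\epsilon>0$, uniformly for $E\in I$ and $1/N\le\eta\le3$,*
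$$\mathbb P\big(\operatorname{dist}(\nu_z,\mu_z)+\operatorname{avg}_e|\tau_e|>\epsilon\big)\le C_\epsilon e^{-c_\epsilon M}.$$

**Proposition 8.** *There is $R=(\log N)^C$ with the following properties for $E\in I$ and $R/N\le\eta\le3$. Call $e$ good if $\|S_e\|\le1-1/R$. Then the number of edges that are not good is $\prec1$. Moreover, on a $z$-independent graph event of probability $1-o(1)$, the bound $\max_x|G_{xx}|\le R$ fails with probability $O(N^{-D})$ for all $D$.*

For the rest of this section, $E\in I$ and $N^{\epsilon-1}\le\eta\le2$.

We **truncate** all messages by projecting $s_e$ onto the disc $|s|\le1-R^{-C_1}$, with $C_1$ large, and $\nu$ now refers to the truncated messages. Inside site observables we truncate $G_{xx}$ in the same way, through its Cayley transform. At the ends of a good edge, $P^TGP=(Q^{-1}+\sigma)^{-1}$ gives $[G_{xx}]\le R^C$. So only $O_\prec(1)$ edges and sites are affected.

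By Lemma 5(b), all empirical averages used below change by at most $\kappa=R^C/M$ when a site is added.

Let $\Omega$ be the event that the sampled edges are good and $\xi\le R^{-C_2}$, with $C_2$ large. Then
$$\mathbb P_0(\Omega^c)\prec1/M.\tag{9}$$
On $\Omega$ no truncation acts at $o$. There the quantities in (8), and their $\eta\partial_z$ derivatives, equal their tree values up to $R^C\xi$.

### C. Convergence of the distribution of the messages

**Lemma 9.** *Let $F(x)$ be either $G_{xx}$, or the mean of $f$ over the messages leaving $x$, where $f\in H^\infty$ and $\|f\|_\infty\le1$. Then $\mathbb E_0F(o)$ equals $m_z[\nu]$ or $T_z\nu(f)$, respectively, up to $O_\prec(1/M)$.*

*Proof.* We may assume that the sampled edges are good. By (8), $F(o)$ is holomorphic in the tail block of $S$, and bounded by $R^C$, within distance $R^{-C}$ of the diagonal matrices with $|s_j|\le1-1/(2R)$. Lemma 5(c) gives
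$$F(o)=F^{\rm tree}+\sum_{j\ne l}A_{jl}(V_o,s_{e_1},\dots,s_{e_d})\,\big(U_{e_j}P_{e_j}^TGP_{e_l}U_{e_l}^T\big)_{11}+O(R^C\xi^2).$$
For $\xi>R^{-C_2}$ this holds trivially.

Sampling with replacement costs $R^C/M$, and then $F^{\rm tree}$ gives the claimed mean. Expand $A_{jl}$ in monomials in the variables $s_{e_j}/(1-1/R)$. By Cauchy's estimates, the coefficients have absolute sum at most $R^C$. Each monomial factorizes over the sampled edges. Its contribution therefore has the form $N^{-2}\alpha^TG\beta$, where $\alpha,\beta$ have bounded entries. This is $O(1/M)$, because $\|G\|\le1/\eta$. ∎

Apply Lemma 6 to $Z=(\nu-T_z\nu)(f)$, with the corresponding $F$. This gives $Z\prec M^{-1/2}$.

Both $\nu$ and $T_z\nu$ are supported in $|s|\le1-R^{-C}$. Up to an error $1/N$, the norm $\|\nu-T_z\nu\|_*$ is thus bounded by the sum of $|Z|$ over $f=s^n$ with $n\le R^{C'}$. Hence $\|\nu-T_z\nu\|_*\prec M^{-1/2}$.

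By Proposition 7, tightness of $\mu_z$ in $\mathbb H$ and Montel's theorem, $\|\nu-\mu_z\|_*$ is small with overwhelming probability. Now (5) yields
$$\|\nu-\mu_z\|_*\prec M^{-1/2}.\tag{10}$$

### D. Energy dependence of the messages

Put $\zeta=\eta+M^{-1/2}$.

**Proposition 10.** $\operatorname{avg}_e\|\eta\dot S_e\|^2\prec\zeta^2$.

*Proof.* Define
$$u_e=-2i\eta\dot s_e\,\frac{1+\bar s_e}{(1+s_e)(1-|s_e|^2)},$$
with $s_e$ truncated in the fraction. Where truncation is inactive, $u_e=\eta\dot g_e/\operatorname{Im}g_e$ and $|u_e|\le1$. Set
$$D=\operatorname{avg}_e\big(|u_e|^2+|\eta\dot\tau_e|^2\big),\qquad \mathcal V=\operatorname{avg}_{e,e'}|u_e-u_{e'}|^2 .$$
It suffices to bound $D$.

At a site $x$ of the enlarged system, let $(g_a,u_a)$ be the incoming data and $(g'_a,u'_a)$ the outgoing data. Compute $h_a,v_a$ from the incoming data. Put $O(x)=(\operatorname{osc}u)^2$ and
$$\Xi(x)=\min\Big\{1,\ \sum_a\big(|g'_a-h_a|^2+|u'_a-v_a|^2+|\eta\dot\tau_a|^2\big)\Big\}.$$
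Set $\Xi(x)=1$ if $x$ has a lead or a truncated message. By (3),
$$O(x)\le R^C\sum_at(g_a,g'_a)\big(|u_a|^2-|u'_a|^2\big)+R^{C'}\Big(\sqrt{\Xi(x)}\sum_a|u_a|+\Xi(x)\Big).$$
The first term cancels exactly when summed over $x$, because $t$ is symmetric.

Let $\bar e$ be the reverse of $e$. Combining this cancellation with (4) and $\operatorname{avg}_e|u_e-u_{\bar e}|^2\le2\mathcal V$, we obtain
$$\bar O^+\le R^C\Big(\sqrt{D^+(\bar\Xi^++\kappa)}+\bar\Xi^++\kappa\Big),\qquad D^+\le R^C\big(\mathcal V^++\bar O^++\bar\Xi^++\kappa\big).\tag{11}$$

For the tree formulas, $u'_a=v_a+\eta h_a^2/\operatorname{Im}h_a$. Hence (8) and (9) give
$$\mathbb E_0\Xi(o)\prec\zeta^2,\qquad \mathcal V\le2\,\mathbb E_0O(o)+O_\prec(1/M).$$

Let $\tilde{\mathbb E}$ be the expectation tilted by $(D^++\kappa)^p$. This weight lies between two powers of $N$, and is within a factor $2^p$ of $(D+\kappa)^p$. Write $\lesssim$ for bounds up to an arbitrarily small power of $N$. Lemma 5(a) gives
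$$\tilde{\mathbb E}\bar\Xi^+\lesssim\zeta^2,\qquad \tilde{\mathbb E}\mathcal V^+\lesssim\tilde{\mathbb E}\bar O^++\zeta^2 .$$
By (11), $\tilde{\mathbb E}D^+\lesssim\zeta(\tilde{\mathbb E}D^+)^{1/2}+\zeta^2$. Therefore
$$\mathbb E(D^++\kappa)^{p+1}\lesssim\zeta^2\,\mathbb E(D^++\kappa)^p ,$$
and induction on $p$ finishes the proof. ∎

### E. The density of states

Let $X=m_N-m$ and $X^+=N^{-1}(\operatorname{Tr}G^+-(N+1)m)$. Consider the observable
$$F_z(x)=G_{xx}+\sum_aw_z(g'_a).$$
Its second term cancels the first-order dependence on $\nu$. Indeed, Lemma 9, (6) and (10) give
$$\mathbb E_0\big[\bar F_z^+-F_z(o)\big]=m_N-m_z[\nu]+d(\nu-T_z\nu)(w_z)+O_\prec(1/M)=X+O_\prec(1/M).\tag{12}$$
Since $|X^+-X|\le C/M$, Lemma 6 already yields
$$X\prec M^{-1/2}.\tag{13}$$

To improve this, we bound $X^+-X$ more accurately. On $\Omega$ we have $\|S\|\le1-1/(2R)$. The $2d\times2d$ matrix $Q$ then satisfies
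$$\|Q\|+\|(\operatorname{Im}Q)^{-1}\|\le CR,\qquad\|\dot Q\|\le CR^2\|\dot S\|.$$
Start from the cut graph without leads.

- Restoring the edges changes the trace of the resolvent by $-\partial_z\log\det(\sigma+Q)$.
- Attaching the leads instead changes it by $-\partial_z\log\det(1-iQ_{\rm heads})$.
- Adding $o$ after the leads changes it by $G^+_{oo}(1+\sum_{j,l}\partial_z\tilde Q_{jl})$.

Each change is at most $R^C(1+\|\dot S\|)$. Proposition 10, Lemma 5(c) and (9) thus give
$$\mathbb E_0|X^+-X|^2\prec\zeta^2/M^2.\tag{14}$$

Let $z'=E+i\eta'$ with $\eta\le\eta'\le2\eta$. Take $Z=X(z)-X(z')$ and $F=F_z-F_{z'}$. When $\Omega$ holds at both points,
$$|F(o)|\le R^C\Big(\eta+\xi(z)+\xi(z')+\sum_j|s_{e_j}(z)-s_{e_j}(z')|\Big).$$
Integrating Proposition 10 from $z$ to $z'$ gives $\mathbb E_0|F(o)|^2\prec\zeta^2$. By (12) and (13), also $\bar F^+\prec\zeta$.

Lemma 6, with (12) and (14), now gives $Z\prec1/M+\zeta/\sqrt M$. Summing over dyadic scales,
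$$X(E+i\eta)-X(E+i\eta')\prec\frac1{N\eta}+\sqrt{\frac{\eta'}N}\qquad(\eta\le\eta'\le1).\tag{15}$$
Together with (13) at $\eta'=1$, this proves the first estimate in part (i) of the theorem.

## V. Statistics of levels and wave-functions

### A. Rigidity

Fix $0<\delta\le1/20$, and put $\eta_0=N^{\delta-1}$ and $\eta_*=N^{-1/10}$.

Smoothing $1_J$ by the Poisson kernel of width $\eta_0$ changes its value at $\lambda$ by at most $C\eta_0/(\eta_0+\operatorname{dist}(\lambda,\partial J))$. For $\eta\ge\eta_0$, the number of levels within $\eta$ of an endpoint is at most $2N\eta\operatorname{Im}m_N\prec N\eta$. Summing over dyadic $\eta$, and using that $\rho$ is bounded,
$$\mathcal N(J)-N\int_J\rho=\frac N\pi\int_J\operatorname{Im}X(E+i\eta_0)\,dE+O_\prec(N^\delta).$$

Let $\eta_1$ be the point of $[\eta_0,\eta_*]$ closest to $N^{-\delta}|J|$. Move the contour up to height $\eta_1$. By the bound on $X$, the vertical sides contribute $O_\prec(1+N^{1/2-\delta}|J|)$. If $\eta_1<\eta_*$, raise the height to $\eta_*$ using (15), at a cost $O_\prec(|J|/\eta_1+|J|\sqrt{N\eta_*})$. The result is
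$$\mathcal N(J)-N\int_J\rho=\frac N\pi\int_J\operatorname{Im}X(E+i\eta_*)\,dE+O_\prec\big(N^\delta+N^{1/2-\delta}|J|\big).\tag{16}$$
Since $X(E+i\eta_*)\prec N^{-1/2}$ and $\delta$ is arbitrary, part (i) follows.

### B. Lower bound on the number variance

We correlate $\mathcal N(J)$ with a sum of local functions of the potential.

**Choice of the local function.** Fix $E_0\in I$. On the Bethe lattice with root $o$, consider
$$Y=\operatorname{Im}\partial_z\log\mathcal G=\operatorname{Im}\frac{1+\sum_{j\le d}\dot\Gamma_j}{V_o-E_0-\sum_{j\le d}\Gamma_j}\in L^2.$$
We claim that $Y$ depends nontrivially on $V_o$. Otherwise this rational function of $V_o$ vanishes identically, which forces $1+\sum_j\dot\Gamma_j=0$. Independence then gives $\dot\Gamma=-1/d$ almost surely. Differentiating (1) gives $\dot\Gamma=\Gamma^2/d$, so $\Gamma=i$ almost surely. This is impossible, since $V$ has a density.

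Products of bounded one-site functions span a dense subspace of $L^2$. Hence there is a real product $\phi=\prod_v\phi_v(V_v)$ over a finite ball with
$$\mathbb E\phi_o(V_o)=0,\qquad\mathbb E[\phi Y]\ne0 .$$
Set $\Theta(z)=\mathbb E[\phi\log\mathcal G]$. By Proposition 3, $\operatorname{Im}\dot\Theta$ has a fixed sign and modulus at least $c$ near $E_0$.

**Transfer to the graph.** Let $\phi^x$ be the copy of $\phi$ centered at $x$, defined through the ordering of half-edges. Set it to zero if the ball is not a tree, which happens at $O_\prec(1)$ sites. We claim
$$\Theta_N:=\frac1N\sum_x\phi^x\log G_{xx}=\Theta+O_\prec(M^{-1/2}).\tag{17}$$

For a product $\chi$ on a finite branch, let $\chi_e$ be its value on the branch behind $e$. Put $\nu^\chi=\operatorname{avg}_e\chi_e\delta_{g_e}$ and $\mu^\chi=\mathbb E[\chi\,\delta_\Gamma]$. Write $\chi=\chi_0(V)\prod_{j\le k}\chi_j$, with $\chi_j$ on the sub-branches.

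Adding a site changes $O(1)$ of the $\chi_e$. The sampled branches are unaffected, except with conditional probability $O_\prec(1/N)$. Thus (8), (9) and Lemma 6 give, as in Sec. IV C,
$$\nu^\chi(f)=\int\mathbb E_V\Big[\chi_0(V)f\Big(\frac1{V-z-\sum_j g_j}\Big)\Big]\prod_{j\le k}\nu^{\chi_j}(dg_j)+O_\prec(M^{-1/2}),$$
with the error measured in $\|\cdot\|_*$. Induction on the depth, starting from (10), gives $\|\nu^\chi-\mu^\chi\|_*\prec M^{-1/2}$.

One further step, with $d$ branches and the kernel $\mathbb E_V[\phi_o(V)\log\mathcal G]$, proves (17). This kernel is holomorphic, and it is bounded because $\mathbb E\phi_o=0$. Truncation costs $O_\prec(1/N)$, since $|\log G_{xx}|\le C\log N$.

**The covariance.** From here on the graph is conditioned to be simple. Let $\Psi=\sum_x\phi^x$, so that $\mathbb E\Psi=0$ and $\mathbb E\Psi^2\le CN$.

The difference $\operatorname{Tr}G-\partial_z\log G_{xx}$ is the trace of the resolvent with $x$ removed. It does not depend on $V_x$. Therefore, at $z=E+i\eta_*$,
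$$\mathbb E[\Psi\operatorname{Im}X]=\mathbb E\operatorname{Im}\dot\Theta_N=\operatorname{Im}\dot\Theta+o(1).$$
The last step uses Cauchy's estimate and (17) on a slightly larger interval.

Now apply (16) with $\delta=\min(\epsilon/2,1/20)$. For $J$ near $E_0$ with $|J|\ge N^{-1/2+\epsilon}$, the error term contributes $o(N|J|)$ to $\mathbb E[\Psi\mathcal N(J)]$. Hence
$$\operatorname{Var}\mathcal N(J)\ge\frac{\mathbb E[\Psi\mathcal N(J)]^2}{\mathbb E\Psi^2}\ge cN|J|^2 .$$
Compactness of $I$ proves part (ii).

### C. Fractal dimensions

Apply Proposition 8 at $\eta=R/N$, on a grid in $I$ of spacing $\eta$. If the eigenvalue of $\psi$ is within $\eta$ of $E$, then
$$|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)\le2R^2/N .$$
This proves part (iii). With Hölder's inequality, it gives $\sum_x|\psi(x)|^{2q}=N^{1-q}(\log N)^{O(1)}$ for each $q>0$.

## VI. Summary, conclusions and perspectives

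**1) Wave-functions.** Every eigenvector in a compact part of the delocalized phase has $D_q=1$ for all $q>0$. There is no multifractal phase inside $\mathcal D$.

**2) Accuracy of the cavity method.** The Bethe-lattice solution predicts the level count in any window up to $N^\epsilon(1+\sqrt N\omega)$. The term $\sqrt N\omega$ cannot be improved.

**3) Level compressibility.** For $\omega\ge N^{\epsilon-1}$, the ratio $\chi_N=\operatorname{Var}\mathcal N/\mathbb E\mathcal N$ is at most $N^\epsilon(\omega+1/(N\omega))$. For $N^{-1/2+\epsilon}\le\omega\le c$, it is at least $c\omega$. The Wigner–Dyson variance therefore cannot persist up to an $N$-independent energy.

The factors $N^\epsilon$ do not resolve the logarithmic variance expected below $N^{-1/2}$, and we make no claim about microscopic GOE correlations. Our constants are also not controlled as $E$ approaches a mobility edge. Determining their growth would connect the theorem with the crossover size of [4].

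## Appendix A: Uniqueness of the delocalized solution

**Uniqueness.** Let $\mu,\tilde\mu$ be fixed points carried by $\mathbb H$. Running both recursions with the same $V$ maps the compact convex set of their couplings continuously into itself. Choose a fixed coupling, by the Schauder–Tychonoff theorem.

Take $d$ independent pairs $\pi_j=(g_j,\tilde g_j)$ with this law, and put $\pi'_a=(h_a,\tilde h_a)$. Then $\pi_a$ and $\pi'_a$ are i.i.d. Define
$$\theta(\pi,\pi')=\frac{|g-\tilde g|\sqrt{\operatorname{Im}h\operatorname{Im}\tilde h}}{|1-gh|\,|1-\tilde g\tilde h|}.$$
This is integrable by Cauchy–Schwarz. Indeed,
$$\frac{(1+|g|^2)\operatorname{Im}h}{|1-gh|^2}\le\operatorname{Im}\frac h{1-gh}+\operatorname{Im}\frac g{1-gh}.$$
Both terms on the right have the law of $\operatorname{Im}\mathcal G$, whose $V$-average is bounded.

With $\delta_j=g_j-\tilde g_j$, the triangle and Cauchy–Schwarz inequalities give
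$$\sum_a\theta(\pi'_a,\pi_a)=|\mathcal G\tilde{\mathcal G}|\sum_a\sqrt{y_a\tilde y_a}\,\Big|\sum_{j\ne a}\delta_j\Big|\le|\mathcal G\tilde{\mathcal G}|\sum_j|\delta_j|\sqrt{(\eta+Y_j)(\eta+\tilde Y_j)}=\sum_j\theta(\pi_j,\pi'_j).$$
The two sides have equal means, so equality holds almost surely. Thus $\delta_1\bar\delta_2\ge0$, and by independence $\delta$ lies on a deterministic ray from the origin.

The output difference $h_a\tilde h_a\sum_{j\ne a}\delta_j$ lies on the same ray. But a product of two points of $\mathbb H$ is never positive. Hence $\delta=0$.

**Other fixed points.** For $\eta>0$, every output lies in $\mathbb H$. For $\eta=0$, the output is real exactly when all inputs are real. A fixed point thus has $\nu(\mathbb R)=\nu(\mathbb R)^k\in\{0,1\}$.

**Continuity.** Since $V$ has a bounded density, $T_z\nu(|g|>\Lambda)\le C/\Lambda$, and $T_z\nu$ is jointly weakly continuous for laws on $\overline{\mathbb H}$.

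For $E\in\mathcal D$, consider the limit points of $\mu_z$ as $z\to E$ in $\mathbb H$. They form a decreasing intersection of compact connected sets, hence a connected set. They are fixed points of $T_E$, and one of them is carried by $\mathbb H$. That one is isolated among the fixed points, so it is the only limit point.

At nearby real energies all limit points are close to this law, so they are not carried by $\mathbb R$. This proves openness and continuity. ∎

## Appendix B: Moments and smoothness on the Bethe lattice

**A propagation lemma.** Consider a $k$-ary branch with top vertex $y$ at level 0, attached to a parent $x$. Give each edge the level of its lower end. Call the $n=k^{3r}$ edges of level $3r$ *terminal*. Suppose $(H-z)\psi=0$ on levels $0,\dots,3r-1$. Call an edge *$b$-small* if $|\psi|\le b$ at both ends.

**Lemma 11.** *There is a fixed family of at most $k^{6\cdot2^r}$ sets, called witnesses, each consisting of $2^r$ terminal edges. If every witness contains a $b$-small edge, then $(y,x)$ is $C^rb$-small.*

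*Proof.* Let $v$ be the lower end of an edge. Suppose at most one edge three levels below fails to be $b$-small. Then $|\psi|\le b$ at all grandchildren of $v$.

Each child $w$ of $v$ has a child $w'$ all of whose lower edges are $b$-small. The equation at $w'$ bounds $\psi(w)$. The equations at $w$ and at $v$ then show that the original edge is $Cb$-small.

So an edge that is not $Cb$-small has two descendants, three levels below, that are not $b$-small. Iterate $r$ times, with at most $k^6$ choices at each branching. ∎

Fix $\epsilon_0>0$ with $2k^6\sqrt{3\epsilon_0}\le e^{-1}$. Suppose some terminal edges are declared *bad*, and any $j$ given ones are all bad with probability at most $(3\epsilon_0)^j$. A union bound gives
$$\mathbb P(\text{at least half of some witness is bad})\le e^{-2^r}.\tag{18}$$

**Moments.** By Proposition 2, there is $R_0$ with $\mathbb P([\Gamma]>R_0)\le\epsilon_0$ uniformly on $I+i(0,3]$.

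Let $\psi$ be the resolvent column at the root of the infinite branch, extended by $\psi(x)=-1$. On the branch, $\eta\|\psi\|^2=\operatorname{Im}\Gamma$. On a terminal edge with lower end $w$ and upper end $l$,
$$\psi(w)=-\Gamma_w\psi(l),\qquad|\psi(l)|^2\operatorname{Im}\Gamma_w\le\operatorname{Im}\Gamma .$$
This edge is therefore $\sqrt{R_0\operatorname{Im}\Gamma}$-small unless $[\Gamma_w]>R_0$. Lemma 11 and (18) give $\mathbb P([\Gamma]>C^{r+1})\le e^{-2^r}$, which bounds all moments.

**Derivatives.** We use induction on the order $j$. Put $u_a=\Gamma_a^{(j)}/\operatorname{Im}\Gamma_a$. Then
$$u'_a:=h_a^{(j)}/\operatorname{Im}h_a=v_a+q_a,$$
where $q_a\operatorname{Im}h_a$ is a polynomial in $h_a$ and lower derivatives. So $q_a$ is bounded in every $L^p$.

The pairs $(\Gamma_a,u_a)$ and $(h_a,u'_a)$ are i.i.d. Hence
$$\mathbb E\,t_a|u_a|^p=\mathbb E\,t_a|u'_a|^p,\qquad\|u'_a-u_a\|_p=\|u_1-u_2\|_p .$$
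Apply Lemma 1 with $R=\eta^{-\epsilon}$, for small $\eta$. The right side of (3) is always nonnegative. The event that some $[\Gamma_a]>R$ is negligible, because $|u_a|\le\eta^{-C}$ deterministically. We obtain
$$\|\operatorname{osc}u\|_p^p\le\eta^{-C\epsilon}(1+\|u_1\|_p)^{p-1},\qquad\|u_1\|_p\le\eta^{-C\epsilon}(1+\|\operatorname{osc}u\|_p).$$
Thus $\|\Gamma^{(j)}\|_p=O(\eta^{-\epsilon})$ for all $p$ and $\epsilon$.

The same argument at order $j+1$, now with $\|q_a\|_p=O(\eta^{-\epsilon})$, gives $\|\Gamma^{(j+1)}\|_p=O(\eta^{-\epsilon})$. Integrating in $\eta$ shows that $\Gamma^{(j)}$ is bounded. This proves Proposition 3. ∎

## Appendix C: Selection of the delocalized solution on the graph

**The messages nearly solve the recursion.** Let $\chi$ be a Lipschitz cutoff, equal to one for $|g|\le\Lambda$ and to zero for $|g|\ge2\Lambda$. A message leaving $o$ has the form $1/(V_o-w)$, with $w$ independent of $V_o$. Its modulus exceeds $\Lambda$ with probability at most $C/\Lambda$. For $p\le M$, Lemma 6 therefore gives
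$$\|\nu(1-\chi)\|_{2p}\le C/\Lambda+C_\Lambda\sqrt{p/M}.\tag{19}$$

Outside an event of conditional probability $C(\nu(1-\chi)+1/\Lambda)$, all sampled messages and all $h_a$ have modulus at most $2\Lambda$. By (8), the $S$-matrices at $o$ are then within $C_\Lambda\xi$ of their diagonal tree values.

Apply Lemma 6 to $\operatorname{avg}_e|\tau_e|$ and to
$$Z=\nu(f_n)-\int\mathbb E_V[f_n(h)\chi(h)]\prod_{j\le k}\chi(g_j)\,\nu(dg_j),\qquad h=\Big(V-z-\sum_jg_j\Big)^{-1},$$
with $\kappa=C_\Lambda/M$. Removing the cutoffs by (19), we find that $\operatorname{dist}(\nu,T_z\nu)+\operatorname{avg}_e|\tau_e|$ also obeys the bound (19).

Choose $\Lambda$ large and $p=\lfloor cM\rfloor$. Markov's inequality gives, for any $\epsilon'>0$ and bounded $z$,
$$\mathbb P\big(\operatorname{dist}(\nu,T_z\nu)+\operatorname{avg}_e|\tau_e|>\epsilon'\big)\le Ce^{-cM}.\tag{20}$$

**The messages cannot jump to a real solution.** Let $\epsilon$ be less than half the distance between $\{\mu_E:E\in I\}$ and the laws on $|s|=1$. Put $\eta_{\max}=C/\epsilon$. At this height $\operatorname{dist}(\nu_z,\mu_z)<\epsilon/2$, because $|s-1|\le2/\eta$ under both laws.

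By compactness and Proposition 2, there is $\epsilon'>0$ such that, for $z\in I+i(0,\eta_{\max}]$,
$$\operatorname{dist}(\nu,T_z\nu)\le\epsilon'\quad\Longrightarrow\quad\operatorname{dist}(\nu,\mu_z)\notin[\epsilon/2,\epsilon].$$
Since $|\eta\dot s|\le1$, the distance $\operatorname{dist}(\nu_z,\mu_z)$ is Lipschitz in $\log\eta$. Descend from $\eta_{\max}$ to $\eta$ along a geometric sequence with ratio close to one. If the event in (20) occurs at none of its points, the distance cannot cross the forbidden interval. The failure probabilities sum to at most $Ce^{-cM}$. This proves Proposition 7. ∎

## Appendix D: Bounds at individual sites

Choose $r$ with $2^r\asymp(\log N)^2$, so that $n=k^{3r}$ is polylogarithmic. Fix a half-edge at $x$, leading to $y$. Call its branch *tree-like* if two conditions hold:

- levels $0,\dots,3r-1$ consist of distinct sites other than $x$;
- the terminal edges end outside these sites and $x$.

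**Claim.** *Let $M\ge Cn^5$. With overwhelming probability, if the branch is tree-like, then*
$$|\psi(x)|^2+|\psi(y)|^2\le C^r\eta\|\psi\|^2\tag{21}$$
*for every $\psi$ such that $(H-z)\psi$ is supported on $x$ and its neighbors outside the branch.*

**Switching.** Write the terminal edges as $(l_\alpha,c_\alpha)$, with $l_\alpha$ in the branch. Sample $n$ distinct edges $e_\alpha=(a_\alpha\to b_\alpha)$ that avoid the branch and $x$. Replace each pair by $(l_\alpha,a_\alpha)$ and $(c_\alpha\to b_\alpha)$, unless this creates a self-loop.

This operation is a measure-preserving involution. It suffices to prove (21) for the switched Hamiltonian $\tilde H$. Below, $G$, $S_\alpha$ and $\Phi_\alpha$ refer to the original one.

By Proposition 7, with overwhelming probability at most a fraction $\epsilon_0$ of the edges has $\|S_e\|>1-c_0$, for a constant $c_0>0$. Fix such a system. Call $\alpha$ *bad* if $\|S_\alpha\|>1-c_0$ or if its switch was skipped. Then (18) applies. For the other indices, $\Phi_\alpha^*\Phi_\alpha\ge c_0$.

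**Removing correlated edges.** Condition on the bad indices and their edges. Let $\mathcal W$ be spanned by the ranges of the bad $\Phi_\alpha$ and by the vectors $G\delta_v$, where $v$ runs over $x$, its neighbors, and all $l_\alpha,c_\alpha$.

For a subspace $\mathcal U$ with orthogonal projection $\Pi$, define
$$\operatorname{ov}(e,\mathcal U)=\|\Pi\Phi_e\|+\eta^{-1/2}\|\Pi P_e\|.$$
By (7) and $\|G\|\le1/\eta$,
$$\operatorname{avg}_e\operatorname{ov}(e,\mathcal U)^2\le C\dim\mathcal U/M.\tag{22}$$

Put $\theta=c_0/(4n)$. Among the indices that are not bad, repeatedly remove one of the following:

- an index $\alpha$ with $\operatorname{ov}(e_\alpha,\mathcal W)>\theta$;
- a pair $\alpha\ne\alpha'$ with $\operatorname{ov}(e_\alpha,\operatorname{ran}\Phi_{\alpha'})>\theta$.

After each step, add the ranges of the removed $\Phi$'s to $\mathcal W$. Its dimension stays $O(n)$.

For a prescribed sequence of indices, (22) bounds the conditional probability of each step by $Cn^3/M$. There are at most $2n^2$ choices per step. So $2^{r-2}$ steps occur with probability at most $(Cn^5/M)^{2^{r-2}}$. Together with (18), this shows that with overwhelming probability every witness contains a surviving index.

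**Surviving edges are small.** Write $\psi=G[(\tilde H-z)\psi+(H-\tilde H)\psi]$. This gives
$$\psi=\psi_0+\sum_{\alpha\text{ surviving}}\Phi_\alpha\beta_\alpha,\qquad\psi_0\in\mathcal W,$$
where, by (7),
$$2\sqrt\eta\,U_\alpha^T\beta_\alpha=\big(\psi(b_\alpha)-\psi(l_\alpha),\ \psi(a_\alpha)-\psi(c_\alpha)\big)^T.$$
All remaining overlaps are at most $\theta$. Hence
$$\|\psi\|^2\ge\frac{c_0}2\Big(\|\psi_0\|^2+\sum_\alpha|\beta_\alpha|^2\Big),\qquad|P_\alpha^T\psi|\le\sqrt\eta\Big(2|\beta_\alpha|+\theta\|\psi_0\|+\theta\sum_{\alpha'}|\beta_{\alpha'}|\Big).$$
So $\psi(a_\alpha)$, $\psi(b_\alpha)$ and $\psi(l_\alpha)$ are all $O(\sqrt\eta\|\psi\|)$. Lemma 11 proves the claim. By a union bound, it holds at all half-edges at once.

**Proof of Proposition 8.** Taking $\psi=G\delta_x$ in (21) gives $|G_{xx}|^2\le C^r\operatorname{Im}G_{xx}$. Thus $|G_{xx}|\le C^r$ whenever $x$ has one tree-like branch.

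Next suppose the ball of radius $3r+2$ around $e=(x,y)$ is a tree. Take $\psi=\Phi_e\beta/(2\sqrt\eta)$, and apply (21) to all branches at $x$ and $y$ that avoid $e$. The equations at $x$ and $y$ then give
$$|\beta|^2\le C^{r+1}\eta\|\psi\|^2=\tfrac14C^{r+1}\langle\beta,(1-S_e^*S_e)\beta\rangle .$$
Hence $e$ is good, for a suitable $R=(\log N)^C$.

It remains to count short cycles in the pairing model [22]. For fixed $j$, the expected number of $j$-tuples of disjoint cycles of length $O(r)$ is at most $(\log N)^{Cj}$. A maximal disjoint family therefore has size $\prec1$. Every short cycle meets this family, so only $O_\prec(1)$ balls are not trees.

Finally, some ball of radius $3r+2$ contains two cycles with probability at most $(\log N)^C/N$. Outside this event every site has a tree-like branch, because $d\ge3$. ∎

## References

[1] R. Abou-Chacra, P. W. Anderson and D. J. Thouless, J. Phys. C **6**, 1734 (1973).

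[2] A. De Luca, B. L. Altshuler, V. E. Kravtsov and A. Scardicchio, Phys. Rev. Lett. **113**, 046806 (2014); V. E. Kravtsov, B. L. Altshuler and L. B. Ioffe, Ann. Phys. **389**, 148 (2018).

[3] A. D. Mirlin and Y. V. Fyodorov, J. Phys. A **24**, 2273 (1991); K. S. Tikhonov, A. D. Mirlin and M. A. Skvortsov, Phys. Rev. B **94**, 220203 (2016).

[4] G. Biroli and M. Tarzia, arXiv:1810.07545.

[5] K. S. Tikhonov and A. D. Mirlin, Phys. Rev. B **99**, 024202 (2019).

[6] A. Klein, Adv. Math. **133**, 163 (1998).

[7] M. Aizenman and S. Warzel, J. Eur. Math. Soc. **15**, 1167 (2013).

[8] A. Aggarwal and P. Lopatto, arXiv:2503.08949.

[9] R. Drogin and C. K. Smart, arXiv:2511.10564.

[10] R. Bauerschmidt, J. Huang and H.-T. Yau, Commun. Math. Phys. **369**, 523 (2019); J. Huang and H.-T. Yau, Commun. Pure Appl. Math. **77**, 1635 (2024).

[11] J. Huang, T. McKenzie and H.-T. Yau, arXiv:2405.12161; Y. He, J. Huang and X. Wang, arXiv:2610.08127; OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026), github.com/openai/math.

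[12] N. Anantharaman and M. Sabri, arXiv:1704.02765.

[13] OpenAI, *Fixed-energy universality for weak Anderson disorder on random regular graphs*, preprint (2026), github.com/openai/math.

[14] S. Liu and P. Lopatto, arXiv:2603.14230.

[15] F. L. Metz and I. Pérez Castillo, Phys. Rev. B **96**, 064202 (2017).

[16] R. Froese, D. Hasler and W. Spitzer, Commun. Math. Phys. **269**, 239 (2007).

[17] J. D. Miller and B. Derrida, J. Stat. Phys. **75**, 357 (1994).

[18] D. J. Aldous and A. Bandyopadhyay, Ann. Appl. Probab. **15**, 1047 (2005).

[19] M. Mézard and G. Parisi, Eur. Phys. J. B **20**, 217 (2001).

[20] S. Chatterjee, Probab. Theory Relat. Fields **138**, 305 (2007).

[21] L. Erdős, B. Schlein and H.-T. Yau, Commun. Math. Phys. **287**, 641 (2009).

[22] N. C. Wormald, *Models of random regular graphs*, in *Surveys in Combinatorics* (Cambridge University Press, 1999).
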